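\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\wl}{\operatorname{wl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Apply}{\textsc{Apply}\xspace}
\newcommand{\Reduce}{\textsc{Reduce}\xspace}
\newcommand{\Update}{\textsc{Update}\xspace}
\newcommand{\Prune}{\textsc{Prune}\xspace}
\newcommand{\LevelConstruct}{\textsc{Level-Construct}\xspace}

\title{Fully Dynamic Feedback Vertex Set and Planar Minor Deletion}
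\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feedback Vertex Set asks for the fewest vertices whose removal leaves a graph without cycles. We study it in general graphs that undergo edge insertions and deletions. Our main result is a deterministic algorithm that maintains a $(2+\eps)$-approximate solution in $O(\log^2 n)$ amortized update time, for every fixed $\eps>0$. Under the Unique Games Conjecture the factor $2$ cannot be improved, even with polynomial update time. The same approach gives a constant approximation, also in $O(\log^2 n)$ time, for hitting the minors from any fixed finite family of connected graphs that contains a planar graph.
\end{abstract}

\section{Introduction}

Breaking all the cycles of a graph is one of the oldest covering problems. It arises in deadlock recovery and in probabilistic inference, and it is a standard test case for approximation and parameterized algorithms.

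Given an undirected graph $G$ on $n$ vertices, a \emph{feedback vertex set} is a set $F$ of vertices such that $G-F$ is a forest. A lightest such set can be approximated within a factor of $2$ \citep{BBF99,BG96,CGHW98}. The problem is at least as hard to approximate as Vertex Cover, so this is optimal under the Unique Games Conjecture \citep{KR08}. More generally, for a finite family $\cF$ of graphs, \emph{$\cF$-Deletion} asks for the fewest vertices whose removal leaves no minor from $\cF$. It has a constant approximation whenever $\cF$ contains a planar graph \citep{FLMS12,GLLMW19}. Examples are deletion to outerplanar graphs and to graphs of bounded treewidth, pathwidth or treedepth.

These algorithms need the whole graph in advance. When the graph changes one edge at a time, we would like to repair the solution much faster than we can recompute it. For Vertex Cover, the simplest problem in the family, this is well understood: the ratio $2+\eps$ can be maintained deterministically in logarithmic update time \citep{BHI15}, following \citep{OR10,BGS11}.

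For Feedback Vertex Set, fast dynamic algorithms are known only in restricted settings. If the optimum is at most $k$, it can be maintained in time $k^{O(k)}\log^{O(1)} n$ \citep{AMV20} (see also \citep{IO14}), and in time $2^{O(k)}\log n$ through dynamic treewidth \citep{Kor25}. If the graph always excludes a fixed topological minor, Bertram, Haun, Jensen and Korhonen \citep{BHJK25} maintain a constant approximation in logarithmic time. For general graphs, the best bound we know for any constant ratio is $\tilde O(n)$. It comes from rerunning a static algorithm every $\eps\OPT$ updates, since the graph has at most $(\OPT+1)n$ edges. To our knowledge, it has been open whether a constant ratio is possible in general graphs with polylogarithmic update time.

\paragraph{Our contribution.} We answer this question, with the optimal ratio. We give a deterministic algorithm that maintains a $(2+\eps)$-approximate feedback vertex set in $O(\eps^{-1}\log^2 n+\eps^{-2}\log n)$ amortized time per update (Theorem~\ref{thm:main}). With vertex weights, it maintains a $(2+\eps)$-approximation of the optimal value and a $(3+\eps)$-approximate solution, and it reports a $(2+\eps)$-approximate solution on request (Theorem~\ref{thm:weighted}). Finally, for every finite family $\cF$ of connected graphs containing a planar graph, we maintain a constant approximation for $\cF$-Deletion in $O(\log^2 n)$ amortized time (Theorem~\ref{thm:minor}). None of these results restricts the graph or the size of the optimum.

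\paragraph{Technical challenges.} Dynamic set cover algorithms do not apply, because one update can create or destroy exponentially many cycles, and the cycles can be long. The static algorithms alternate between discarding the tree-like parts of the graph and charging each remaining vertex according to its degree. Both operations are unstable. One edge can bring a long path back into play and change every later charge. Moreover, the factor $2$ relies on a final pass that makes the solution minimal, and minimality is a global property.

\paragraph{Our techniques.} We build on the idea behind the algorithm of D\"utting, Fusco, Lattanzi, Norouzi-Fard and Zadimoghaddam \citep{DFLNZ23} for dynamic submodular maximization. Their data structure has levels of geometrically decreasing capacity. A level makes a decision only while its pool of candidates is large, so that the decision survives many updates, and it leaves the fragile decisions to later levels, which are cheaper to rebuild. The state is then analyzed as a single run of a sequential algorithm.

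Our pool consists of the edges outside a spanning forest. In place of sampling from the pool, we spread a charge over all of it. A charge made when the pool has $\mu$ edges loses only an $\eps$ fraction of its value during the next $\eps\mu$ updates, whatever those updates are. We also show that minimality is needed only at vertices that are responsible for few edges, so the last pass can run on a graph about as small as the solution. For $\cF$-Deletion the pool consists of subgraphs with small boundary, and we prove that either many of them can be merged, or the optimum meets many of them.

\paragraph{Additional related works.} Our charges are a variant of those in the static primal-dual algorithms \citep{BBF99,BG96,CGHW98}. Keeping a slightly outdated dual solution is familiar from dynamic set cover \citep{AAGPS19,BHN19}, and periodic recomputation from dynamic matching \citep{GP13}. Tree paths are compressed inside a hierarchy of non-tree edges in \citep{HLT01}. Our algorithm for $\cF$-Deletion uses the insight of \citep{FLMS12} that, in a graph without reducible parts, every solution has large total degree. It merges many small parts at once, as in \citep{BH98,BHJK25}, and it keeps the parts well linked, an idea we take from \citep{Kor25}.

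\section{Preliminaries}\label{sec:prel}

The input graph $G$ is simple. Graphs in the analysis may have parallel edges, which form cycles of length two, but no loops. We write $d_H(v)$ for the degree of $v$ in $H$ and $c(H)$ for the number of components. Functions on vertices are extended to sets by summation. The \emph{cyclomatic number} $\mu(H)=|E(H)|-|V(H)|+c(H)$ is the dimension of the cycle space. Deleting an edge lowers it by one if the edge is on a cycle, and leaves it unchanged otherwise. We have
\begin{equation}\label{eq:excess}
\sum_{v\in V(H)}(d_H(v)-2)=2\mu(H)-2c(H).
\end{equation}
We denote by $\core(H)$ the largest subgraph of $H$ with minimum degree at least two. It contains every such subgraph, and in particular every cycle.

\paragraph{Fully dynamic model.} The graph starts with $n$ vertices and no edges, and we allow $O(n)$ time for initialization. Each update inserts or deletes an edge. An edge that is inserted again counts as a new edge. Vertices have positive integer weights $w(v)$ that fit in $O(1)$ machine words, and $\OPT$ is the weight of an optimal solution for the current graph. We fix $\eps\in[1/n,1/10]$. Within the data structure we scale the weights so that $w(v)\ge n/\eps$ for all $v$.

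\paragraph{Dynamic trees.} A forest with vertex weights can be maintained under links and cuts in $O(\log n)$ worst-case time. In the same time one can test connectivity, add a number to the weights on a path, and find a lightest vertex or the first edge of a path \citep{ST83,AHLT05}.

The \emph{compression} of a forest on a vertex set $U$ keeps $U$ and the paths between vertices of $U$, and suppresses the vertices of degree two outside $U$. It has size $O(|U|)$ and can be computed in $O(|U|\log n)$ time \citep{ABT20}. Indeed, in a top tree \citep{AHLT05}, split all the clusters above one edge at each vertex of $U$. This leaves $O(|U|\log n)$ clusters. Replace those with two boundary vertices by edges, then prune and suppress.

\paragraph{Rates.} Let $H$ have minimum degree at least two. A \emph{petal} at $v$ is a cycle through $v$ whose other vertices all have degree two. A \emph{hub} is a vertex of degree at least three that has a petal. The \emph{rate} of $v$ is
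\[
r_H(v)=\begin{cases} d_H(v)-2 & \text{if $v$ is a hub,}\\ d_H(v)-1 & \text{otherwise.}\end{cases}
\]
Rates are positive on $V(H)$, and we set them to zero elsewhere. Parts $(i)$ and $(iii)$ below adapt the inequalities of \citep{BBF99,CGHW98}.

\begin{lemma}\label{lem:rates}
Let $H$ have minimum degree at least two, and let $S\subseteq V(H)$.
\begin{itemize}
\item[$(i)$] $r_H(S)\ge\mu(H)-\mu(H-S)$.
\item[$(ii)$] If $H\subseteq H^+$ and $H^+$ has minimum degree at least two, then $r_H(S)\le r_{H^+}(S)$.
\item[$(iii)$] If all but at most $q$ vertices of $S$ lie on a cycle of $H$ with no other vertex of $S$, then $r_H(S)\le 2\mu(H)+q$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Mark $r_H(v)$ edges at each $v\in S$. If $v$ is not a hub, spare any one edge. If it is, spare one edge of a petal and one edge outside this petal. The only cycle that uses an edge of a petal is the petal itself. So every cycle through $S$ has a marked edge, and deleting the marked edges leaves cyclomatic number at most $\mu(H-S)$.

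$(ii)$ Let $v\in S$. If $d_{H^+}(v)>d_H(v)$, then $r_{H^+}(v)\ge d_H(v)-1\ge r_H(v)$. Otherwise $v$ has the same edges in both graphs. A petal at $v$ in $H^+$ then starts in $H$, and it stays in $H$ because $H$ has no vertex of degree one. Hence $v$ is a hub of $H$ if it is a hub of $H^+$.

$(iii)$ Let $S'$ be the set of vertices of $S$ that have such a cycle and are not hubs. Then $r_H(S)\le\sum_{v\in S}(d_H(v)-2)+|S'|+q$. By \eqref{eq:excess}, it suffices to show that
\[
|S'|\le\sum_{v\notin S}(d_H(v)-2)+c(H).
\]
Assign each $v\in S'$ to the component $K$ of $H-S$ that contains the rest of its cycle. Suppose $K$ receives $s$ vertices. At least $2s$ edges leave $K$, and $K$ is connected, so
\[
x_K:=\sum_{v\in K}(d_H(v)-2)\ge 2s-2 .
\]
Also $x_K\ge0$. Thus $x_K\ge s$, unless $s=1$ and $x_K=0$. In that case the cycle is a petal at the assigned vertex. This vertex is not a hub, so it has degree two, and the cycle is a whole component of $H$ with a single vertex of $S$. This happens at most $c(H)$ times.
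\end{proof}

\section{The Algorithm}\label{sec:alg}

We first describe the levels, in a form that we reuse in Appendix~\ref{app:minor}, and then what is computed inside them. Until Section~\ref{sec:together} we assume that there are at most $n^2$ updates.

The levels drive a \emph{process}: a data structure with a nonnegative integer \emph{size} $\Psi$, initially zero, and two procedures. For parameters $a,\tau\ge1$ we require the following worst-case bounds.
\begin{itemize}
\item[(P1)] $\Apply(u)$ registers the update $u$. It raises $\Psi$ by at most $a$ and takes $O(a\tau)$ time.
\item[(P2)] $\Reduce(\theta)$ is called with $\theta\ge1/2$ and $\Psi\le4\theta$. It ends with $\Psi\le\theta$ and takes $O(\theta\tau)$ time. It leaves the initial state unchanged.
\end{itemize}

\paragraph{Initialization.} Fix a \emph{slack} $\lambda\le 1/a$ and an integer $L$ with $\lambda2^{L-1}\ge n^2$. Level $\ell\in\{0,\dots,L\}$ has capacity $\theta_\ell=2^{L-1-\ell}$. It has a buffer $B_\ell$, which lists the updates since the level was last built, and a journal of the memory writes that the process made when the level was built. Both start empty. There is only one copy of the process, and the journals let us rewind it.

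\paragraph{Handling updates.} Insertions and deletions are treated alike. The index $\ell$ below exists because $\lambda\theta_L<1$. It is positive because $\lambda\theta_0\ge n^2$.

\begin{algorithm}[H]
\caption{$\Update(u)$}
\begin{algorithmic}[1]
\STATE Append $u$ to $B_0,\dots,B_L$
\STATE Let $\ell$ be the smallest index with $|B_\ell|>\lambda\theta_\ell$
\STATE Undo and erase the journals of levels $L,L-1,\dots,\ell$
\STATE Call $\LevelConstruct(\ell)$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{$\LevelConstruct(\ell)$}
\begin{algorithmic}[1]
\STATE Call $\Apply(u)$ for each $u\in B_{\ell-1}$, in order of arrival
\STATE Call $\Reduce(\theta_\ell)$
\STATE $B_\ell\gets\emptyset$
\STATE \textbf{if} $\ell<L$ \textbf{then} call $\LevelConstruct(\ell+1)$
\end{algorithmic}
\end{algorithm}

\begin{observation}\label{obs:size}
After each update, $|B_\ell|\le\lambda\theta_\ell$ for all $\ell$. In each call of $\LevelConstruct(\ell)$ we have $|B_{\ell-1}|\le\lambda\theta_{\ell-1}$, and \Reduce starts with $\Psi\le4\theta_\ell$.
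\end{observation}
\begin{proof}
The buffers before the first overflowing one respect their bounds, and the others are emptied in order. By induction, level $\ell-1$ leaves size at most $\theta_{\ell-1}$. Its buffer adds at most $a\lambda\theta_{\ell-1}\le\theta_{\ell-1}$, and $2\theta_{\ell-1}=4\theta_\ell$.
\end{proof}

\paragraph{The process for Feedback Vertex Set.} Each edge of $G$ is either in a \emph{working graph} $W$ or is \emph{owned} by one of its endpoints. We store $W$ as a forest $T$ together with a \emph{pool} $A$ of further edges, and the size is $\Psi=|A|$. We keep the list of edges owned by each vertex, and the set $X$ of vertices whose list is nonempty. Each vertex has a residual weight $\tilde w(v)$, initially $w(v)$. We also keep a number $\Phi$, initially zero.

\Apply puts an inserted edge in $A$, and removes a deleted edge from wherever it is stored. \Reduce is given below. We call an iteration of its loop a \emph{step}. Steps are numbered by a counter that is part of the state. We use $a=1$, $\tau=\log n$, $\lambda=\eps$ and $L=O(\log n)$.

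\begin{algorithm}[H]
\caption{$\Reduce(\theta)$}
\begin{algorithmic}[1]
\STATE $H\gets\core(W)$
\WHILE{$\mu(H)>\theta$}
\STATE Pick $v\in V(H)$ minimizing $\lfloor\tilde w(v)/r_H(v)\rfloor$, and let $\gamma$ be this minimum
\STATE $\tilde w(u)\gets\tilde w(u)-\gamma\, r_H(u)$ for all $u\in V(H)$
\STATE $\tilde w(v)\gets0$, \quad $\Phi\gets\Phi+\gamma\,\mu(H)$
\IF{$v$ lies on a cycle of $H$}
\STATE Remove from $W$ the edges of $H$ at $v$, and make $v$ their owner
\ENDIF
\STATE $H\gets\core(H-v)$
\ENDWHILE
\STATE Scan $A$, moving to $T$ each edge that joins two different trees
\end{algorithmic}
\end{algorithm}

At the start of each step, $H$ is a subgraph of $W$ that contains all its cycles, so $\mu(H)=\mu(W)$. The same holds when the loop ends. After the last line $T$ is a spanning forest of $W$, and thus $|A|=\mu(W)\le\theta$.

\paragraph{Reporting a solution.} A vertex of $X$ is \emph{large} if it owns more than $2+2/\eps$ edges, and \emph{small} otherwise. Its \emph{key} is the earliest step at which it acquired one of the edges it now owns. The following routine improves $X$ without changing the data structure.

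\begin{algorithm}[H]
\caption{\Prune}
\begin{algorithmic}[1]
\STATE $F\gets X$
\FOR{each small $v\in X$, by decreasing key}
\STATE \textbf{if} $F\setminus\{v\}$ is a feedback vertex set of $G$ \textbf{then} $F\gets F\setminus\{v\}$
\ENDFOR
\STATE \textbf{Return} $F$
\end{algorithmic}
\end{algorithm}

\section{Approximation Guarantee}\label{sec:approx}

Fix the moment after some update. We first identify the state with one run of the process in which nothing is undone.

\begin{lemma}\label{lem:run}
The current state is the result of applying all updates so far to the initial state, in order of arrival, with calls $\Reduce(\theta_1),\dots,\Reduce(\theta_L)$ placed among them in this order. At most $\lambda\theta_\ell$ updates follow the call $\Reduce(\theta_\ell)$. In particular, the current size is zero.
\end{lemma}
\begin{proof}
Let $i_\ell$ be the number of the update at which level $\ell$ was last built, or zero if it was never built. Building a level also builds the later ones, so $0=i_0\le i_1\le\dots\le i_L$. The journal of level $\ell$ records the updates $i_{\ell-1}+1,\dots,i_\ell$, followed by $\Reduce(\theta_\ell)$. All other work has been undone. The updates after $i_\ell$ are those in $B_\ell$, so Observation~\ref{obs:size} bounds their number. Since $\theta_L=1/2$, the last call ends with size zero and no update follows it.
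\end{proof}

From now on we consider only this run. Since the final $W$ is a forest, $X$ is a feedback vertex set of $G$, and so is the output $F$ of \Prune.

For step $j$, let $W_j$ and $H_j$ be the graphs at its start, and let $\gamma_j$ be its value of $\gamma$. Write $r_j=r_{H_j}$ and $\mu_j=\mu(H_j)$, so that $\Phi=\sum_j\gamma_j\mu_j$. A step of $\Reduce(\theta)$ has $\mu_j>\theta$. Hence Lemma~\ref{lem:run} gives the property on which the analysis rests:
\begin{equation}\label{eq:robust}
\text{at most $\eps\mu_j$ updates follow step $j$.}
\end{equation}
Residual weights never become negative. When a vertex is first picked, the remainder that is set to zero is less than its rate, and so less than $n\le\eps w(v)$. Therefore
\begin{equation}\label{eq:paid}
\sum_j\gamma_jr_j(v)\le w(v)\ \text{ for all } v,
\qquad
\sum_j\gamma_jr_j(v)\ge(1-\eps)w(v)\ \text{ for } v\in X .
\end{equation}

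\begin{lemma}\label{lem:dual}
$(1-\eps)\Phi\le\OPT$.
\end{lemma}
\begin{proof}
Let $O$ be an optimal solution for the current graph. If we remove from $H_j-O$ the edges deleted after step $j$, we get a subgraph of the forest $G-O$. So $\mu(H_j-O)\le\eps\mu_j$ by \eqref{eq:robust}, and Lemma~\ref{lem:rates}$(i)$ gives $r_j(O)\ge(1-\eps)\mu_j$. Multiply by $\gamma_j$, sum over $j$, and apply \eqref{eq:paid}.
\end{proof}

For the upper bounds only steps with $\gamma_j>0$ matter. At such a step every vertex of $H_j$ has positive residual weight, so \emph{no vertex of $H_j$ was picked before step $j$}.

\begin{lemma}\label{lem:three}
If $\gamma_j>0$, then $r_j(X)\le(3+\eps)\mu_j$.
\end{lemma}
\begin{proof}
Each vertex of $X\cap V(H_j)$ acquires edges at some step $i\ge j$, and that step lowers $\mu(W)$. We have $\mu(W_j)=\mu_j$, and later updates raise $\mu(W)$ by at most $\eps\mu_j$ in total. Thus $|X\cap V(H_j)|\le(1+\eps)\mu_j$. Apply Lemma~\ref{lem:rates}$(iii)$ with $q=|X\cap V(H_j)|$.
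\end{proof}

\begin{lemma}\label{lem:two}
If $\gamma_j>0$, then $r_j(F)\le(2+\eps)(1+\eps)\mu_j$.
\end{lemma}
\begin{proof}
Add to $W_j$ all the edges inserted after step $j$, and let $H^+$ be the core of the result. Then $\mu(H^+)\le(1+\eps)\mu_j$ by \eqref{eq:robust}, and $H_i\subseteq H^+$ for all $i\ge j$. Let $S=F\cap V(H_j)$. Every vertex of $S$ has key at least $j$.

Let $v\in S$ be large. The edges it owns lie in graphs $H_i$ with $i\ge j$, so $d_{H^+}(v)-2>2/\eps$. By \eqref{eq:excess}, there are at most $\eps\mu(H^+)$ such vertices.

Let $v\in S$ be small, and let $F'\supseteq F$ be the set held by \Prune when it examined $v$. Since $v$ was kept, some cycle of $G$ meets $F'$ only in $v$. An edge of $G$ that left the working graph before step $j$ has an owner with key less than $j$. This owner is in $F'\setminus\{v\}$, so the cycle does not use that edge. Hence each edge of the cycle is in $W_j$ or was inserted later. The cycle therefore lies in $H^+$, and it contains no other vertex of $S$.

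Parts $(ii)$ and $(iii)$ of Lemma~\ref{lem:rates} now give $r_j(S)\le r_{H^+}(S)\le(2+\eps)\mu(H^+)$.
\end{proof}

Multiplying the last two bounds by $\gamma_j$ and using \eqref{eq:paid}, we obtain the guarantee.

\begin{theorem}\label{thm:approx}
After every update, $X$ and the output $F$ of \Prune are feedback vertex sets, and
\[
(1-\eps)\Phi\le\OPT\le w(F)\le\frac{(2+\eps)(1+\eps)}{1-\eps}\,\Phi,
\qquad
w(X)\le\frac{3+\eps}{1-\eps}\,\Phi .
\]
\end{theorem}

\section{Running Time Analysis}\label{sec:time}

We store $T$ and $\tilde w$ in a dynamic tree, so (P1) is immediate. For (P2), note that $\core(W)$ can be much larger than the pool. We therefore never construct it.

\begin{lemma}\label{lem:reduce}
If $|A|\le4\theta$, then $\Reduce(\theta)$ can be executed in $O(\theta\log n)$ time.
\end{lemma}
\begin{proof}
Compress $T$ on the endpoints of $A$. Each edge of the compression stands for a path of $T$, and $\core(W)$ is contained in the union of these paths and $A$. The inner vertices of one path have rate one while they are in $H$, and they leave $H$ together. So they all lose the same weight, and only a lightest one needs to be considered for picking. Subdivide each compressed edge by this vertex, if its path has inner vertices, and add $A$. We run the loop on this graph of size $O(\theta)$. Degrees, hubs and cyclomatic numbers are preserved.

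First run the loop until $H$ is empty, computing only the picked vertices and the values $\gamma$. Let $\Gamma$ be the sum of the values $\gamma$ so far. The quantity $\Gamma+\lfloor\tilde w(v)/r_H(v)\rfloor$ changes only when the rate of $v$ changes. We keep these quantities in a heap, and update $\tilde w(v)$ only when the rate changes or $v$ leaves $H$. To recognize hubs, we maintain $H$ with its vertices of degree two suppressed, so that petals appear as loops. Each edge is deleted once and each vertex is suppressed at most once, and each of these events changes $O(1)$ rates. This pass takes $O(\theta\log n)$ time.

Next, replay the deletions backwards with a union-find structure to get $\mu(H)$ at every step. This tells us where to stop. It also tells us which picked vertices lie on a cycle, namely those whose step lowers $\mu(H)$. Now repeat the loop up to the stopping point.

Finally, write back the residual weights with $O(1)$ path operations per compressed edge and vertex. Cut the tree edges that became owned, each of which is the first edge of a known path, and scan $A$. These are $O(\theta)$ dynamic tree operations.
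\end{proof}

\begin{lemma}\label{lem:levels}
For any process satisfying \textup{(P1)} and \textup{(P2)}, the amortized time of \Update is $O(L\tau/\lambda)$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:size}, building level $\ell$ takes $O(\lambda\theta_{\ell-1}a\tau+\theta_\ell\tau)=O(\theta_\ell\tau)$ time. The capacities decrease geometrically, so this bound also covers the recursive calls. Undoing a journal is charged to the work that wrote it. \Update starts at level $\ell$ only after more than $\lambda\theta_\ell$ updates have passed since that level was built. Each level thus costs $O(\tau/\lambda)$ per update.
\end{proof}

\begin{lemma}\label{lem:prune}
\Prune can be executed in $O((1+|X|)\,\eps^{-1}\log n)$ time.
\end{lemma}
\begin{proof}
Small vertices own $O(|X|/\eps)$ edges, and scanning these gives their keys. Compress $T$ on $X$ and the endpoints of these edges, and add the edges. Call the result $Q$. If $F\subseteq X$ contains all large vertices, then $G-F$ is a forest exactly when $Q-F$ is. Maintain the components of $Q-F$ by union-find. A vertex can be dropped from $F$ exactly when its edges to $Q-F$ end in pairwise distinct components.
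\end{proof}

\section{Putting it Together}\label{sec:together}

To allow any number of updates, we restart whenever the data structure has processed $n^2$ of them. We undo all journals, empty the buffers, and insert the current edges. There are fewer than $n^2/2$ of these, so the amortized time grows by a constant factor. Theorem~\ref{thm:approx} and Section~\ref{sec:time} then give the following.

\begin{theorem}\label{thm:weighted}
There is a deterministic fully dynamic algorithm for weighted Feedback Vertex Set with $O(\eps^{-1}\log^2n)$ amortized update time. It maintains a $(2+O(\eps))$-approximation of $\OPT$ and a $(3+O(\eps))$-approximate solution $X$. On request, it reports a $(2+O(\eps))$-approximate solution in $O((1+|X|)\,\eps^{-1}\log n)$ time.
\end{theorem}

With unit weights, occasional requests are enough. This is the argument of \citep{GP13}, and it applies to every $\cF$-Deletion problem.

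\begin{lemma}\label{lem:lazy}
Suppose that an $\alpha$-approximate solution to an unweighted $\cF$-Deletion problem can be reported in $O((1+\OPT)R)$ time, where $R\ge1$, and let $\eps\le1/(2\alpha)$. Then a solution with ratio $\alpha(1+\eps)/(1-\alpha\eps)$ can be maintained explicitly in $O(R/\eps)$ additional amortized time.
\end{lemma}
\begin{proof}
After receiving a solution $F$, handle the next $\lfloor\eps|F|\rfloor$ updates by adding one endpoint of each inserted edge. At the following update, request a new solution. An update changes $\OPT$ by at most one. So, between requests, our solution has size at most $(1+\eps)|F|$, while $\OPT\ge|F|/\alpha-\eps|F|$. The new request costs $O((1+|F|)R)$ and is charged to $\lfloor\eps|F|\rfloor+1$ updates.
\end{proof}

With unit weights $|X|=O(\OPT)$, so we can take $R=\eps^{-1}\log n$. Rescaling $\eps$ gives our main result.

\begin{theorem}\label{thm:main}
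There is a deterministic fully dynamic algorithm that explicitly maintains a $(2+\eps)$-approximate minimum feedback vertex set in $O(\eps^{-1}\log^2n+\eps^{-2}\log n)$ amortized update time.
\end{theorem}

A constant ratio below $2$ with polynomial update time would give a static algorithm with the same ratio, which is NP-hard under the Unique Games Conjecture. The update time is within a logarithmic factor of optimal for fixed $\eps$. Indeed, an algorithm with any finite ratio detects whether $G$ is acyclic. It can therefore test whether two vertices of a forest are connected, by briefly inserting an edge between them, and this problem needs $\Omega(\log n)$ time per operation \citep{PD06}.

In Appendix~\ref{app:minor} we run a different process in the same levels and prove the following.

\begin{theorem}\label{thm:minor}
Let $\cF$ be a finite family of connected graphs, at least one of them planar. There is a deterministic fully dynamic algorithm that explicitly maintains an $O(1)$-approximate solution to unweighted $\cF$-Deletion in $O(\log^2n)$ amortized update time. The constants depend only on $\cF$.
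\end{theorem}

\section{Conclusions and Future Directions}

We have shown that Feedback Vertex Set can be maintained in general graphs with essentially its static ratio and polylogarithmic update time, and that constant ratios extend to planar minor deletion. Our time bounds are amortized. Worst-case bounds are known for dynamic set cover \citep{BCP25}, and it would be interesting to have them here, or to reach $O(\log n)$ time.

Two questions about weights remain. The solution that we maintain explicitly has ratio $3+\eps$, and we do not know whether this can be improved. Our algorithm for $\cF$-Deletion needs unit weights, although static weighted treewidth deletion has a constant approximation \citep{Wlo25}.

\appendix

\section{Planar minor deletion}\label{app:minor}

In this section we prove Theorem~\ref{thm:minor}. We may assume that every graph in $\cF$ has an edge, since otherwise all vertices must be deleted. As $\cF$ contains a planar graph, the graphs with no minor from $\cF$ have treewidth at most some constant $\eta$ \citep{RS86}. We maintain a set $X$ of $O(\OPT)$ vertices and a decomposition of $G-X$ on which the problem can be solved exactly.

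A vertex set is \emph{well linked} if any two of its subsets $S_1,S_2$ of equal size are joined by $|S_1|$ vertex-disjoint paths. Let $\wl(H)$ be the largest size of such a set in $H$. We use the known bounds \citep{Reed97,HW17}
\begin{equation}\label{eq:wl}
\tw(H)+1\le\wl(H)\le4(\tw(H)+1).
\end{equation}
We need the following constants, which we make no attempt to optimize:
\begin{gather*}
t=4\eta+3,\qquad b=2(t+1),\qquad f(0)=1,\qquad f(j)=b2^j(2f(j-1)+j),\\
\varphi=f(b)+b,\qquad \kappa=2^{3\varphi+b},\qquad \beta=\frac1{12\cdot2^{t+1}b\varphi},\qquad \delta=\frac{\beta}{(b\kappa)^2}.
\end{gather*}

\paragraph{Pieces.} The state consists of a set $X$, initially empty, a \emph{load} for each vertex, initially zero, and a rooted forest whose leaves are the edges of $G$. The nodes of this forest are called \emph{pieces}, and the edges of a piece are the leaves below it. Each inner node \emph{absorbs} a set of vertices, possibly empty. A vertex is absorbed by at most one node, and by none if it is in $X$. The \emph{interior} of a piece $P$ is the set of vertices absorbed in its subtree. Its \emph{boundary} $\partial P$ is the set of endpoints of its edges that are neither interior nor in $X$. Every piece satisfies three invariants.
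\begin{itemize}
\item[(I1)] All edges at an interior vertex of $P$ belong to $P$.
\item[(I2)] $|\partial P|\le b$, and $P$ has at most $b\kappa^2$ children.
\item[(I3)] Any disjoint $S_1,S_2\subseteq\partial P$ of equal size are joined by $|S_1|$ vertex-disjoint paths that use edges of $P$ and whose inner vertices are interior to $P$.
\end{itemize}
A leaf satisfies these invariants, and moving boundary vertices to $X$ preserves them.

A root with nonempty boundary is \emph{active}. By (I1), no vertex on its boundary is absorbed. The \emph{torso} of a set of active pieces is the graph on the union of their boundaries in which each boundary is a clique. Let $H$ be the torso of all active pieces, and let $N(\cdot)$ denote open neighborhoods in $H$. Let $\deg(v)$ be the number of active pieces with $v$ on their boundary. The size of the process is $\Psi=\sum_v\deg(v)$. We keep the active pieces in a list.

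\begin{lemma}\label{lem:lift}
Suppose that $S_1$ and $S_2$, both of size $s$, are joined by $s$ vertex-disjoint paths in the torso of some active pieces. Then they are joined by $s$ vertex-disjoint paths made of edges of these pieces. The new paths use only vertices of the old paths and interior vertices of the pieces.
\end{lemma}
\begin{proof}
Orient the paths from $S_1$ to $S_2$, and assign each of their edges to a piece whose boundary contains both its ends. If two consecutive edges are assigned to the same piece, replace them by one edge assigned to that piece. Eventually the edges assigned to each piece form a matching. By (I3), we can replace this matching by disjoint paths from its tails to its heads. Interiors of different roots are disjoint, and the in-degree and out-degree of each boundary vertex are unchanged. Following the arcs from $S_1$ gives the required paths.
\end{proof}

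\paragraph{Merging pieces.} Two active pieces with the same boundary are \emph{twins}. We merge them by giving them a common parent that absorbs nothing. This preserves the invariants.

A nonempty $K\subseteq V(H)$ is \emph{linked} if any disjoint $S_1,S_2\subseteq N(K)$ of equal size are joined in $H$ by $|S_1|$ vertex-disjoint paths, each with at least one inner vertex and with all inner vertices in $K$. A \emph{chip} is a connected set $K\subseteq V(H)$ with $|K|\le\kappa$, $|N(K)|\le b$, and $\deg(v)\le\kappa$ for all $v\in K$. A \emph{candidate} is a linked chip, or a union of $b$ distinct chips with the same neighborhood $B$. In the second case the chips are different components of $H-B$, so their union is linked: route each path through a chip of its own.

To \emph{absorb} a candidate $K$, create a node that absorbs $K$, whose children are the active pieces with boundary meeting $K$. Its boundary is $N(K)$. Invariants (I1) and (I2) are immediate, and (I3) follows from Lemma~\ref{lem:lift} applied to the children. Two candidates \emph{conflict} if some active boundary meets both. Candidates that do not conflict can be absorbed simultaneously.

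\paragraph{The process.} To \Apply a deletion, remove the leaf of the edge and all its ancestors. To \Apply the insertion of $uv$, remove the nodes that absorb $u$ or $v$ and all their ancestors, and create a leaf for $uv$. The surviving children of removed nodes become roots, and the invariants still hold.

$\Reduce(\theta)$ performs \emph{rounds} while $\Psi>\theta$. Each round carries out the first of the following actions that applies.
\begin{enumerate}
\item If a maximal set of disjoint pairs of twins has at least $\delta\Psi$ pairs, merge each pair.
\item Compute a maximal family of nonconflicting candidates. If it has at least $\delta\Psi$ members, absorb them all.
\item \emph{Charge.} Let $D$ be the largest power of two such that the vertices with $\deg(v)\ge D$ have total degree at least $\delta\Psi$. Add $\min\{1,\deg(v)/D\}$ to the load of each $v\in V(H)$, and move to $X$ those whose load is now at least one.
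\end{enumerate}

\begin{lemma}\label{lem:rounds}
This process satisfies \textup{(P1)} and \textup{(P2)} in the algorithm of Section~\ref{sec:alg}, with $\tau=1$, $a=O(\log n)$, $\lambda=1/a\le\delta$ and $L=O(\log n)$.
\end{lemma}
\begin{proof}
Each merge or absorption lowers $\Psi$ by at least one. A charge moves to $X$ all vertices of degree at least $D$. So every round lowers $\Psi$ by at least $\delta\Psi$, and a call with $\Psi\le4\theta$ has $O(1)$ rounds.

A round takes $O(\Psi)$ time. After renumbering $V(H)$, twins are found by radix sort. Each vertex is in $O(1)$ chips, which can be listed and tested for being linked in constant time. Group the chips by neighborhood, again by radix sort. Chips in the same group do not conflict. For each group in turn, discard the chips that conflict with earlier choices, choose all remaining linked chips, and bundle the rest $b$ at a time, leaving fewer than $b$. This gives a maximal family. A charge takes linear time, and loads are dyadic numbers with $O(\log n)$ bits.

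Each round raises the height of the forest by at most one. Every state results from at most $L$ calls of \Reduce, so by induction over the levels the height is $O(L)$. Thus \Apply removes $O(L)$ nodes and exposes $O(L)$ roots, whose stored boundaries we refresh by dropping the vertices of $X$. It takes $O(L)$ time and raises $\Psi$ by at most $a=CL$, for a constant $C\ge1/\delta$. Take the least $L\ge1$ with $2^{L-1}\ge CLn^2$.
\end{proof}

By Lemma~\ref{lem:levels}, the amortized update time is $O(\log^2n)$. We now show that the algorithm charges only when the optimum can pay.

\begin{lemma}\label{lem:linked}
Let $j\le b$, and let $Y\subseteq V(H)$ have $|N(Y)|\le j$ and $|Y|\ge f(j)$. Then $Y$ contains a connected linked set with at most $j$ neighbors, or $b$ distinct connected sets with the same neighborhood, of size at most $j$.
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$, take any component of $H[Y]$. Let $j\ge1$. We are done if $b$ components of $H[Y]$ have the same neighborhood. Otherwise there are fewer than $b2^j$ components, and one of them, $K$, has at least $2f(j-1)+j$ vertices.

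If $K$ is linked, we are done. If not, let $S_1,S_2\subseteq N(K)$ violate the definition. Let $J$ be $H[K\cup S_1\cup S_2]$ without the edges inside $S_1\cup S_2$. By Menger's theorem, a set $Z$ with $|Z|<|S_1|$ separates $S_1$ from $S_2$ in $J$. Let $Y_1$ consist of the vertices of $K\setminus Z$ reachable from $S_1\setminus Z$ in $J-Z$, and let $Y_2$ be the rest of $K\setminus Z$. Then
\[
N(Y_1)\subseteq Z\cup(N(K)\setminus S_2),\qquad N(Y_2)\subseteq Z\cup(N(K)\setminus S_1).
\]
Both neighborhoods have at most $j-1$ vertices. One of $Y_1,Y_2$ has at least $f(j-1)$ vertices, and we apply induction to it.
\end{proof}

Let $O$ be an optimal solution for the current graph, and consider the run given by Lemma~\ref{lem:run}.

\begin{lemma}\label{lem:dichotomy}
In every charging round with $|O|\le\delta\Psi$, we have $\deg(O)\ge2\delta\Psi$.
\end{lemma}
\begin{proof}
Suppose that $\deg(O)<2\delta\Psi$. We show that the second action applies, a contradiction. If $\Psi\le\kappa$, every component of $H$ is a linked chip, and one candidate is enough since $\delta\Psi\le1$. So assume $\Psi>\kappa$.

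Call an active piece \emph{bad} if it has a twin, if one of its edges is deleted later in the run, if its interior meets $O$, or if its boundary meets $O$. The first action did not apply, so fewer than $3\delta\Psi$ pieces have a twin. By Lemma~\ref{lem:run}, at most $\lambda\Psi\le\delta\Psi$ updates follow the round. The last two conditions account for at most $|O|+\deg(O)\le3\delta\Psi$ pieces. In total, at most $7\delta\Psi$ pieces are bad. There are at least $\Psi/b$ active pieces, so at least $\Psi/(2b)$ are good.

Let $H'$ be the torso of the good pieces. By Lemma~\ref{lem:lift}, a well-linked set of $H'$ is well linked in $G-O$. Since $\tw(G-O)\le\eta$, the bounds \eqref{eq:wl} give $\tw(H')\le t$. Thus $H'$ is $t$-degenerate and has at most $2^t|V(H')|$ nonempty cliques. The boundaries of good pieces are distinct cliques, so
\[
|V(H')|\ge\frac{\Psi}{2^{t+1}b}\ge\varphi .
\]

Take a rooted binary tree decomposition of $H'$ of width at most $t$, and assign each vertex to the highest node whose bag contains it. We may assume that each node receives at most one vertex. Working upwards, cut off a subtree as soon as at least $\varphi$ vertices are assigned to it, and join the remainder at the root to an adjacent part. This partitions the tree into connected parts with between $\varphi$ and $3\varphi$ assigned vertices each. The parts form a tree, so at least half of them are adjacent to at most two others. There are at least $|V(H')|/(6\varphi)\ge2\beta\Psi$ such parts.

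For each such part, let $Y$ be the set of vertices that occur only in its bags. At most $2(t+1)=b$ other vertices occur in these bags. Hence $f(b)\le|Y|\le3\varphi$, and $Y$ has at most $b$ neighbors in $H'$. The sets $Y$ are disjoint. At most $7b\delta\Psi\le\beta\Psi$ of them meet the boundary of a bad piece, and we discard those.

A remaining set $Y$ has the same neighborhood in $H$ as in $H'$. The active boundaries that meet $Y$ are distinct subsets of $Y\cup N(Y)$, so $\deg(v)\le\kappa$ on $Y$. By Lemma~\ref{lem:linked}, $Y$ contains a candidate. We have thus found at least $\beta\Psi$ disjoint candidates.

Any candidate meets at most $b\kappa^2$ active boundaries, which together have at most $(b\kappa)^2$ vertices. So it conflicts with at most $(b\kappa)^2$ of the disjoint candidates. Every maximal nonconflicting family therefore has at least $\beta\Psi/(b\kappa)^2=\delta\Psi$ members.
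\end{proof}

\begin{lemma}\label{lem:modulator}
$|X|\le6|O|/\delta$.
\end{lemma}
\begin{proof}
Split the run just before the first round with $\delta\Psi<|O|$, if there is one.

Consider a charging round in the first part. It adds at most $\Psi/D$ load in total. The vertices of degree at least $2D$ have total degree less than $\delta\Psi$, and every other vertex $v$ receives at least $\deg(v)/(2D)$. By Lemma~\ref{lem:dichotomy}, $O$ receives at least $\delta\Psi/(2D)$, which is at least a $\delta/2$ fraction of the total. No load ever exceeds two, so the first part adds at most $4|O|/\delta$ load. It moves at most that many vertices to $X$.

Suppose the second part starts with size $\Psi_0<|O|/\delta$. By Lemma~\ref{lem:run}, later updates raise the size by at most $a\lambda\Psi_0=\Psi_0$ in total. Rounds never raise the size, and each vertex moved to $X$ lowers it. So the second part moves at most $2\Psi_0<2|O|/\delta$ vertices to $X$.
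\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
It remains to solve the problem on $G-X$. Consider graphs with at most $b$ labeled boundary vertices. Two of them with the same labels have the same \emph{type} if, whenever both are glued along the boundary to the same graph, either both results or neither have a minor from $\cF$. Having such a minor is expressible in monadic second-order logic, so there are finitely many types \citep{Cou90}. The type of a graph glued from several parts is determined by their types and by the pattern of identifications.

When we create a piece $P$, we compute a table of constant size. Let $B$ be its boundary at that time, and let $G_P$ consist of its interior, $B$, and the edges of $P$ among these vertices. For each $B'\subseteq B$ and each type, the table gives the fewest interior vertices whose removal from $G_P-B'$ leaves a graph of that type with boundary $B\setminus B'$. We compute it in constant time from the tables of the children. We try all subsets of the absorbed set and all types for the children, treating the vertices of $X$ as removed. The table stays valid if vertices of $B$ later enter $X$, as we then use only the entries in which they belong to $B'$.

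After each update $\Psi=0$, so every root has empty boundary. Thus $G-X$ is the disjoint union of isolated vertices and of the graphs induced by the interiors of the roots. The members of $\cF$ are connected, so the optimum for $G-X$ is the sum of the optima of the roots, which we read from their tables. We keep a list of the inactive roots whose optimum is positive.

To report an optimal solution $Y$ for $G-X$, follow optimal table entries downwards from these roots, skipping every child whose entry is zero. Each visited node has a vertex of $Y$ in its interior, so this takes $O(1+|Y|\log n)$ time. The set $X\cup Y$ is feasible for $G$. Since $|Y|\le\OPT$, Lemma~\ref{lem:modulator} gives $|X\cup Y|\le(1+6/\delta)\OPT$. The theorem follows from Lemma~\ref{lem:lazy}, with $R=\log n$ and a small constant $\eps$, and from the restarts of Section~\ref{sec:together}.
\end{proof}

\end{document}
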